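\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\exc}{exc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{problem}{Problem}

\title{The minimum number of intersection points of\\ pairwise intersecting closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1995, Richter and Thomassen conjectured that $n$ pairwise intersecting Jordan curves in the plane, no three through a point, have at least $(1-o(1))n^2$ intersection points. This was confirmed by Pach, Rubin and Tardos. We solve the problem exactly: for every $n\ge4$ the minimum is $(n-1)(n-2)$, and it is attained by circles. The special case of pseudocircles is Gr\"unbaum's digon conjecture, which thus gets a new proof. We also show that on orientable surfaces of positive genus, pairwise crossing pseudocircles can form superlinearly many digons. For contractible pseudocircles we determine the maximum up to a polylogarithmic factor.
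\end{abstract}

\section{Introduction}

A finite family of Jordan curves is \emph{simple} if any two of its curves have finitely many common points and no point lies on three of them. It is \emph{pairwise intersecting} if any two of its curves meet. A common point of two curves is a \emph{crossing} if one curve passes there to the other side of the other curve. Two curves \emph{touch} if they have exactly one common point. In the plane the number $\crs(a,b)$ of crossings of $a$ and $b$ is even, so touching curves do not cross.

How few intersection points can a simple pairwise intersecting family of $n$ curves have? Without touching pairs there are at least $n(n-1)$, and each touching pair saves one point. There can be quadratically many touching pairs, but the known examples pay for them with many additional crossings. Richter and Thomassen met this question while studying crossing numbers of products of cycles.

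\begin{conjecture}[Richter and Thomassen~\cite{RT95}]\label{conj:RT}
A simple pairwise intersecting family of $n$ Jordan curves in the plane has at least $(1-o(1))n^2$ intersection points.
\end{conjecture}

They proved the lower bound $\frac34n^2-O(n)$, which Mubayi~\cite{Mu02} raised to $\frac45n^2-O(n)$. Salazar~\cite{Sa99} verified the conjecture when any two curves meet a bounded number of times. Pach, Rubin and Tardos verified it first for convex curves~\cite{PRT16} and then in general~\cite{PRT18}. They showed that the intersection points outnumber the touching pairs by a factor of $\Omega((\log\log n)^{1/12})$, which gives the lower bound $n^2-O(n^2/(\log\log n)^{1/12})$. Even the best possible factor $\log n$, which they conjectured, would by the same deduction leave an error term of order $n^2/\log n$.

On the other side there is the following example, essentially due to Gr\"unbaum~\cite{G72}. For $n\ge4$, take the lines $y=\pm1$ and $n-2$ unit circles centered on the segment from $(-1,0)$ to $(1,0)$, two of them at its endpoints. Invert in a point that lies on none of these curves. The result is a simple family of $n$ circles in which $2n-2$ pairs touch and all other pairs cross twice. It has $n(n-1)-(2n-2)=(n-1)(n-2)$ intersection points. We show that no family of curves has fewer.

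\begin{theorem}\label{thm:main}
Every simple pairwise intersecting family of $n\ge2$ Jordan curves in the plane has at least $(n-1)(n-2)$ intersection points. This is best possible for every $n\ge4$.
\end{theorem}

Theorem~\ref{thm:main} comes from an inequality between touchings and crossings. Define the \emph{excess} of a family $\F$ by
\[
\exc(\F)=\sum_{\{a,b\}\subseteq\F}\max\{\crs(a,b)-2,\,0\}.
\]

\begin{theorem}\label{thm:excess}
A simple pairwise intersecting family $\F$ of $n\ge2$ Jordan curves in the plane has at most $2n-2+\exc(\F)$ touching pairs.
\end{theorem}

Closed curves any two of which cross twice and have no other common point are called \emph{pairwise crossing pseudocircles}. A \emph{digon} is a face of their arrangement that is a disk bounded by two edges. Digons can be shrunk to touching points, and pseudocircles have no excess. So Theorem~\ref{thm:excess} contains the following statement, conjectured by Gr\"unbaum~\cite{G72} in 1972.

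\begin{corollary}[Ackerman, Dam\'asdi, Keszegh, Pinchasi and Raffay~\cite{ADKPR}]\label{cor:grunbaum}
A simple family of $n\ge3$ pairwise crossing pseudocircles in the plane forms at most $2n-2$ digons.
\end{corollary}

Special cases had been settled in~\cite{ANPPSS04,FRS23,circles}. The proof in~\cite{ADKPR} draws the bipartite double cover of the digon graph, checks that independent edges cross evenly, and applies the Hanani--Tutte theorem. Its case analysis depends on every two curves crossing only twice.

We keep the double cover, but draw a different graph: the \emph{complete} bipartite graph on two copies of $\F$, with the edge $ab$ running along $a$ and $b$. Our main observation is that two touching pairs $(a,b)$ and $(a',b')$ control the crossings of the two \emph{switched} edges $ab'$ and $a'b$. To count exactly, we replace planarity by linear algebra in characteristic two, where each unit of excess costs one linear equation. The ingredients are van Kampen's invariant~\cite{vK33,Tutte70}, the bipartite stresses of Kalai, Nevo and Novik~\cite{KNN16}, and the idea of Papadakis and Petrotou~\cite{PP20} that natural quadratic forms with generic coefficients are anisotropic in characteristic two. We prove what we need from each of these. Linear algebra on intersection numbers of edges is also behind the recent proof of Zarankiewicz's conjecture~\cite{OAI26}.

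The authors of~\cite{ADKPR} asked for the maximum number of digons on the closed orientable surface $M_g$ of genus $g$. It turns out that the linear bound is special to the sphere. Below, $\alpha(n)$ is the inverse Ackermann function.

\begin{theorem}\label{thm:surfaces}
Fix $g\ge1$, and consider simple families of $n$ pairwise crossing pseudocircles on $M_g$.
\begin{enumerate}
\item[(i)] Such a family can form $\Omega(n^{4/3})$ digons.
\item[(ii)] Such a family can form $\Omega(n\alpha(n))$ digons even if all its curves are contractible.
\item[(iii)] If all the curves are contractible, then there are $O(n\log^{c}n)$ digons, where $c$ and the implied constant depend only on $g$.
\end{enumerate}
\end{theorem}

\subsection{Outline}
Section~\ref{sec:tools} contains the topological and algebraic tools. Theorems~\ref{thm:main} and~\ref{thm:excess} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:surfaces} in Section~\ref{sec:surfaces}. Section~\ref{sec:remarks} lists what remains open.

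\section{Terminology and tools}\label{sec:tools}

The union of a simple family is a finite plane graph. After a homeomorphism of the plane we may therefore assume that the curves are polygonal. The \emph{sides} of a Jordan curve are the two components of its complement. If $b$ touches $a$, then $b\setminus a$ is connected, so it lies in one side of $a$. We say that $b$ touches $a$ \emph{from} that side.

\begin{prop}\label{prop:side}
In a simple pairwise intersecting family, all the curves that touch a given curve $a$ do so from the same side.
\end{prop}

\begin{proof}
Two curves touching $a$ from different sides could meet only on $a$, and no point lies on three curves.
\end{proof}

In a simple family of $n\ge3$ pairwise crossing pseudocircles, on any surface, no two curves form more than one digon. Otherwise the boundaries of two digons would cover one of the two curves, and no third curve could cross it. Hence the digons have pairwise disjoint closures, and we can shrink any set of them to touching points by local redrawings. Conversely, touching points can be opened into small digons. In particular, Theorem~\ref{thm:excess} implies Corollary~\ref{cor:grunbaum}.

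\medskip
Let $P$ and $Q$ be polygonal paths in the plane such that no endpoint of either lies on the other. We write $P\cdot Q\in\mathbb F_2$ for the parity of their number of crossings after a small generic perturbation. It does not depend on the perturbation. If $P$ and $Q$ are arcs of two different curves of a simple family, then $P\cdot Q$ counts modulo $2$ the crossings of those curves that lie on both arcs.

Let $A$ and $B$ be disjoint finite sets, and let $K_{A,B}$ be the complete bipartite graph between them. Take independent indeterminates $s_a$ $(a\in A)$ and $r_b$ $(b\in B)$, and let $\mathbb K$ be the field of rational functions in them over $\mathbb F_2$. A \emph{stress} is a function $\omega\colon A\times B\to\mathbb K$ such that
\begin{align}
\sum_{b}\omega(a,b)=\sum_{b}\omega(a,b)\,r_b&=0\qquad\text{for every }a\in A,\label{eq:rows}\\
\sum_{a}\omega(a,b)=\sum_{a}\omega(a,b)\,s_a&=0\qquad\text{for every }b\in B.\label{eq:cols}
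\end{align}
Given a stress, we assign to each unordered pair of independent edges $ab'$, $a'b$ of $K_{A,B}$ the \emph{weight}
\begin{equation}\label{eq:weight}
z(ab',a'b)=\omega(a,b)\,\omega(a',b')\,(s_a+s_{a'})(r_b+r_{b'}).
\end{equation}
Note the switch: the stress is evaluated on the other two edges spanned by the four vertices.

A \emph{drawing} of $K_{A,B}$ maps the vertices to distinct points and the edges to polygonal paths between them. The paths may overlap and may intersect themselves. The drawing is \emph{admissible} if, whenever $z(e,f)\ne0$, no endpoint of $e$ lies on $f$. For an admissible drawing put
\[
\Phi=\sum z(e,f)\,(e\cdot f),
\]
where the sum is over the unordered pairs of nonzero weight. The next lemma is van Kampen's argument.

\begin{lemma}\label{lem:invariance}
For a given stress, $\Phi$ has the same value in all admissible drawings.
\end{lemma}

\begin{proof}
We first check that for every edge $e$ and every vertex $v$ not incident with it,
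\begin{equation}\label{eq:cycle}
\sum_{f\ni v,\ f\text{ independent of }e}z(e,f)=0.
\end{equation}
Let $e=ab'$. If $v=a'\in A$, the sum is $\omega(a',b')(s_a+s_{a'})\sum_{b}\omega(a,b)(r_b+r_{b'})$, since the term $b=b'$ is zero. It vanishes by~\eqref{eq:rows}. The case $v\in B$ follows in the same way from~\eqref{eq:cols}.

Consider two admissible drawings. Applying a piecewise linear homeomorphism of the plane to one of them, we may assume that they place the vertices at the same points. Pass from one to the other by replacing one edge at a time. All the intermediate drawings are admissible.

Suppose that $e$ is being replaced. Its old and new paths form a closed curve. Let $w(v)$ be the parity of the winding number of this curve around the vertex $v$, and put $w(v)=0$ if $v$ lies on the curve. If $f=uv$ and $z(e,f)\ne0$, then $u$ and $v$ are off the curve, and $e\cdot f$ changes by $w(u)+w(v)$. So $\Phi$ changes by $\sum_v w(v)\sum_{f\ni v}z(e,f)$, which is zero by~\eqref{eq:cycle}.
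\end{proof}

\begin{lemma}\label{lem:nonzero}
If the stress is not identically zero, then $\Phi\ne0$ in every admissible drawing.
\end{lemma}

\begin{proof}
Order $A$ and $B$, place them in these orders on two parallel lines, and use straight edges. By Lemma~\ref{lem:invariance} it suffices to consider this drawing. For $a<a'$, the edges $ab'$ and $a'b$ cross exactly when $b<b'$. Therefore
\[
\Phi=\sum_{a<a'}(s_a+s_{a'})\,\varphi(a,a'),\qquad\text{where}\quad
\varphi(a,a')=\sum_{b<b'}\omega(a,b)\,\omega(a',b')(r_b+r_{b'}).
\]
We use this definition of $\varphi$ for all $a,a'\in A$. It has three properties. First, $\varphi$ is symmetric, because by~\eqref{eq:rows}
\[
\varphi(a,a')+\varphi(a',a)=\sum_{b,b'}\omega(a,b)\,\omega(a',b')(r_b+r_{b'})=0 .
\]
Second, $\sum_{a'\in A}\varphi(a,a')=0$ by~\eqref{eq:cols}. Third, again by~\eqref{eq:rows},
\[
\varphi(a,a)=\sum_b\omega(a,b)\,r_b\sum_{b'\ne b}\omega(a,b')=\sum_b\omega(a,b)^2\,r_b .
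\]
Using these in turn, we get
\[
\Phi=\sum_a s_a\sum_{a'\ne a}\varphi(a,a')=\sum_a s_a\,\varphi(a,a)=\sum_{a,b}\omega(a,b)^2\,s_ar_b .
\]
After multiplying $\omega$ by a common denominator, we may assume that its values are polynomials. The square of a polynomial over $\mathbb F_2$ has only even exponents. So in every monomial of $\omega(a,b)^2s_ar_b$, the variables with an odd exponent are exactly $s_a$ and $r_b$. Different pairs $(a,b)$ therefore contribute different monomials, and nothing cancels.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:excess}}\label{sec:main}

\subsection{A bipartite version}

Let $\A$ and $\B$ be families of Jordan curves in the plane, not necessarily disjoint, and let $G\subseteq\A\times\B$ be a set of touching pairs. We regard $G$ as a bipartite graph, so a curve that belongs to both families gives two vertices. We write $N(v)$ for the set of neighbors of $v$. Call $G$ \emph{one-sided} if, for every vertex $v$, all the curves of $N(v)$ touch $v$ from the same side.

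\begin{theorem}\label{thm:bipartite}
Suppose that $\A\cup\B$ is simple, that $|\B|\ge2$, and that every curve of $\A$ meets every curve of $\B$. Then every one-sided set $G\subseteq\A\times\B$ of touching pairs satisfies
\[
|G|\le 2|\A|+2|\B|-4+\exc(\A)+\exc(\B).
\]
\end{theorem}

Let us first deduce the main results. Let $\F$ be as in Theorem~\ref{thm:excess}, with $t$ touching pairs. Take $\A=\B=\F$, and let $G$ consist of all $2t$ ordered touching pairs. By Proposition~\ref{prop:side}, $G$ is one-sided. Hence $2t\le4n-4+2\exc(\F)$, which is Theorem~\ref{thm:excess}.

Two curves of $\F$ that do not touch have at least $\max\{2,\crs(a,b)\}$ common points. No point is common to two different pairs. So the number of intersection points is at least
\[
t+2\left(\binom n2-t\right)+\exc(\F)\ \ge\ n(n-1)-(2n-2)=(n-1)(n-2).
\]
Together with the example in the introduction, this proves Theorem~\ref{thm:main}.

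In the rest of this section we prove Theorem~\ref{thm:bipartite}. Suppose that $|G|$ exceeds the stated bound. We will find a nonzero stress and an admissible drawing with $\Phi=0$, contradicting Lemma~\ref{lem:nonzero}.

\subsection{Choosing the stress}

For each $(a,b)\in\A\times\B$ fix a point $p(a,b)\in a\cap b$. If $a$ and $b$ are the same curve, choose it on no other curve. In either case, $p(a,b)$ lies on no curve other than $a$ and $b$.

We look for a stress $\omega$ on $\A\times\B$ that vanishes outside $G$, so there are $|G|$ unknowns. Conditions~\eqref{eq:rows} and~\eqref{eq:cols} consist of $2|\A|+2|\B|$ equations, four of which are redundant. Indeed, let $u_b$ stand either for $\sum_a\omega(a,b)$ or for $\sum_a\omega(a,b)s_a$. By~\eqref{eq:rows} we have $\sum_bu_b=\sum_bu_br_b=0$. The $r_b$ are distinct, so if all but two of the $u_b$ vanish, then all of them do.

We add equations for the pairs that cross more than twice. Let $(a,a')$ be an ordered pair of distinct curves of $\A$ with $\crs(a,a')=2k>0$. The crossings cut $a$ into $2k$ arcs. Apart from their points on $a'$, these arcs lie alternately in the two sides of $a'$. For each of these arcs $I$ we require
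\begin{equation}\label{eq:arcs}
\sum_{b'\in N(a'):\ p(a,b')\in I}\omega(a',b')=0.
\end{equation}
For $b'\in N(a')$, the point $p(a,b')$ is not on $a'$, because $a'$ differs from both $a$ and $b'$. It lies on $b'$, so it is in the side from which the neighbors of $a'$ touch $a'$. Hence $k$ of the $2k$ equations~\eqref{eq:arcs} are empty. The other $k$ add up to $\sum_{b'}\omega(a',b')=0$, which is already part of~\eqref{eq:rows}.

Thus the ordered pair $(a,a')$ contributes at most $k-1$ new equations, and the unordered pair at most $\crs(a,a')-2$. In total we have added at most $\exc(\A)$ equations. We impose the same conditions with the roles of $\A$ and $\B$ exchanged, which adds at most $\exc(\B)$ more.

By our assumption on $|G|$, there are more unknowns than independent equations. Fix a nonzero solution $\omega$.

\subsection{Drawing $K_{\A,\B}$ along the curves}

Orient every curve. For each vertex $v$ choose a point $o_v$ on the curve $v$ and on no other curve. Choose these points distinct from each other and from all the points $p(a,b)$. Let $P_{ab}$ be the arc of $a$ from $o_a$ to $p(a,b)$, and let $Q_{ab}$ be the arc of $b$ from $o_b$ to $p(a,b)$. Place $v$ at $o_v$, and draw the edge $ab$ as $P_{ab}$ followed by the reverse of $Q_{ab}$.

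\begin{prop}\label{prop:switch}
This drawing is admissible. If $z(ab',a'b)\ne0$, then
\[
(ab')\cdot(a'b)=P_{ab'}\cdot P_{a'b}+Q_{ab'}\cdot Q_{a'b}.
\]
\end{prop}

\begin{proof}
By~\eqref{eq:weight}, both $(a,b)$ and $(a',b')$ belong to $G$. So each of the curves $a,b'$ differs from each of the curves $a',b$. The edge $ab'$ lies in $a\cup b'$ and the edge $a'b$ lies in $a'\cup b$. It follows that none of $o_a$, $o_{b'}$, $p(a,b')$ lies on the edge $a'b$, and likewise with the two edges exchanged. This proves admissibility, and allows us to expand
\[
(ab')\cdot(a'b)=P_{ab'}\cdot P_{a'b}+Q_{ab'}\cdot Q_{a'b}+P_{ab'}\cdot Q_{a'b}+Q_{ab'}\cdot P_{a'b}.
\]
The third term counts crossings of $a$ with $b$, and the fourth counts crossings of $b'$ with $a'$. Both pairs touch, so both terms are zero.
\end{proof}

\subsection{The weighted crossings cancel}

By Proposition~\ref{prop:switch} we have $\Phi=\Phi_\A+\Phi_\B$, where $\Phi_\A$ collects the terms $P\cdot P$ and $\Phi_\B$ the terms $Q\cdot Q$. By symmetry it is enough to show that $\Phi_\A=0$. For distinct $a,a'\in\A$ put
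\[
S(a,a')=\sum_{b\in N(a)}\ \sum_{b'\in N(a')}\omega(a,b)\,r_b\;\omega(a',b')\;(P_{ab'}\cdot P_{a'b}).
\]
The product $P_{ab'}\cdot P_{a'b}$ is defined also when $b=b'$, since the endpoints of the first arc are off $a'$ and those of the second are off $a$. The terms with $b=b'$ cancel in $S(a,a')+S(a',a)$. Hence
\[
\Phi_\A=\sum_{\{a,a'\}\subseteq\A}(s_a+s_{a'})\bigl(S(a,a')+S(a',a)\bigr).
\]

\begin{prop}\label{prop:cancel}
We have $S(a,a')=0$ for all distinct $a,a'\in\A$.
\end{prop}

\begin{proof}
Let $X$ be the set of crossings of $a$ and $a'$. We may assume that $X$ is not empty. Counting the products $P_{ab'}\cdot P_{a'b}$ crossing by crossing gives $S(a,a')=\sum_{x\in X}\lambda(x)\mu(x)$, where
\[
\lambda(x)=\sum_{b'\in N(a'):\ x\in P_{ab'}}\omega(a',b'),\qquad
\mu(x)=\sum_{b\in N(a):\ x\in P_{a'b}}\omega(a,b)\,r_b .
\]
Traverse $a$ from $o_a$, and let $x,y$ be consecutive points of $X$. Then $\lambda(x)+\lambda(y)$ is the sum of $\omega(a',b')$ over those $b'$ for which $p(a,b')$ lies between $x$ and $y$. This is zero by~\eqref{eq:arcs}. So $\lambda$ is a constant, and
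\[
S(a,a')=\lambda\sum_{b\in N(a)}\omega(a,b)\,r_b\,|X\cap P_{a'b}|.
\]
The arc $P_{a'b}$ runs from $o_{a'}$ to $p(a',b)\in b\setminus a$. It crosses $a$ an odd number of times exactly when these two points lie in different sides of $a$. Since $G$ is one-sided, this parity is the same for all $b\in N(a)$. Thus $S(a,a')$ is a multiple of $\sum_b\omega(a,b)r_b$, which is zero by~\eqref{eq:rows}.
\end{proof}

We conclude that $\Phi=0$, although $\omega\ne0$. This contradicts Lemma~\ref{lem:nonzero} and proves Theorem~\ref{thm:bipartite}. \qed

\section{Proof of Theorem~\ref{thm:surfaces}}\label{sec:surfaces}

For the lower bounds it is enough to construct, on the torus, simple families in which many pairs touch and all other pairs cross twice. We then open the touching points into digons and attach $g-1$ handles inside some other face.

A \emph{wire} is a curve running through a rectangle from left to right. We list wires from bottom to top. In a \emph{transition} from one order to another, two wires cross once if the orders disagree on them, and otherwise do not meet. In a \emph{fan}, a group of consecutive wires reverses its order, and the wire directly above the group touches each of its members once. A parabola together with some of its tangents is a model for a fan.

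\subsection{Arbitrary pseudocircles}

We adapt the usual way of turning incidences into tangencies. By a construction of Erd\H os (see~\cite{PA95}), there are $\lfloor n/2\rfloor$ points and $\lceil n/2\rceil$ lines with $\Omega(n^{4/3})$ incidences. After a projective transformation we may assume that the points have distinct $x$-coordinates and that no two lines are parallel. We may also assume that the open unit square contains the points and all intersections of the lines, and that every line meets both vertical sides of the square.

Work on the torus $\mathbb R^2/(3\mathbb Z)^2$. Continue each line from the unit square by its mirror image in $x=1$, and then horizontally from $x=2$ to $x=3$. This gives closed curves, any two of which cross twice.

For each given point $p$, take the vertical circle through $p$ and delete from it a short gap around $p$. Let $b_p$ be the boundary of a thin neighborhood of the remaining arc. It crosses twice every closed curve that avoids $p$, while the curves through $p$ pass through the gap. Redraw the latter near $p$ as a fan with the tip of $b_p$ above them. Now each incidence has become a touching pair.

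In the band $1<y<3$, the curves $b_p$ consist of vertical strands $L_1,R_1,L_2,R_2,\dots$, in this order from left to right. Inside the band, move them to the order $L_1,L_2,\dots,R_1,R_2,\dots$ and back. Then any two curves $b_p$ cross exactly twice. A small perturbation away from the touching points makes the family simple. This proves~(i).

\subsection{Contractible pseudocircles: the lower bound}

Hart and Sharir~\cite{HS86} constructed sequences on $m$ symbols, of length $\Omega(m\alpha(m))$, in which consecutive terms differ and there is no subsequence $aa'aa'a$ with $a\ne a'$. Take such a sequence with $m=\lfloor n/3\rfloor$. Call a term \emph{inner} if it is neither the first nor the last occurrence of its symbol. A \emph{run} is a maximal interval of inner terms. There are $k\le2m$ runs, and together they have $\Omega(n\alpha(n))$ terms. Append new symbols, once each, until there are $n-k$ symbols. We will have one curve for each symbol and curves $b_1,\dots,b_k$ for the runs.

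Write $F^\uparrow$ and $F^\downarrow$ for the orders of the symbols by increasing and by decreasing first occurrence. Define $L^\uparrow$ and $L^\downarrow$ similarly for the last occurrence. While the sequence is being read, each symbol is \emph{waiting} before its first occurrence, \emph{finished} after its last occurrence, and \emph{active} in between. At each moment order the symbols as follows: first the waiting ones in the order $F^\downarrow$, then the finished ones in the order $L^\uparrow$, and then the active ones by increasing next occurrence. This order starts as $F^\downarrow$ and ends as $L^\uparrow$.

Suppose that $a$ first occurs before $a'$. Deleting the other symbols and merging repetitions leaves $aa'$, $aa'a$ or $aa'aa'$. In the case $aa'a$ we call the pair \emph{nested}; then $a'$ is always below $a$. In the other two cases the symbols swap exactly once. For $aa'$ this happens at the first $a'$, and for $aa'aa'$ at the last term of the first group of $a'$.

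Such an $a$ cannot be followed immediately by $a'$ within a run, since this would create $aa'aa'a$. So the symbols of a run are distinct and appear in the order $F^\downarrow$. Just before the run they are the lowest active symbols, and by the previous paragraph any two of them swap during the run.

We now draw all the wires in three rectangles. On both vertical sides of each rectangle, the symbols are below the wires $b_j$.

\begin{itemize}
\item In $W_0$ the symbols follow the changing order above, and the other wires start in the order $b_1,\dots,b_k$. At a term that is not inner we perform a transition. At the $j$th run, $b_j$ descends across the active symbols that are not in the run, forms a fan with the symbols of the run, and goes back up. It then crosses $b_{j+1},\dots,b_k$, and a transition brings the symbols to their order after the run.

\item In $W_1$ the wires start in the order $F^\uparrow,b_1,\dots,b_k$. They make a transition to the increasing order of positions in the sequence, where a symbol is represented by its first occurrence and $b_j$ by its run. Then they make a transition back.

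\item In $W_2$ the wires start in the order $L^\downarrow,b_k,\dots,b_1$. They make a transition to the decreasing order of positions, where a symbol is represented by its last occurrence. Then they make a transition back.
\end{itemize}

A symbol $a$ meets $b_j$ in exactly one rectangle: in $W_0$, $W_1$ or $W_2$ according as $a$ is active, waiting or finished during the $j$th run. They touch if $a$ occurs in the run, and otherwise they cross twice.

Close up the wires with six untwisted bands, each leading from the right side of a rectangle to the left side of another and containing a transition. Three bands, attached to the lower parts of the sides, carry the symbols in the cyclic order $W_0,W_1,W_2$. The other three, attached to the upper parts, carry the wires $b_j$ in the cyclic order $W_0,W_2,W_1$.

Two wires $b_i,b_j$ cross once in $W_0$ and once between $W_2$ and $W_1$. The symbols pass through the orders $F^\downarrow,L^\uparrow,F^\uparrow,L^\downarrow,F^\downarrow$. A nested pair crosses once in each of the second and fourth steps, and any other pair once in each of the first and third. So every pair of curves touches or crosses twice, and $\Omega(n\alpha(n))$ pairs touch.

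The rectangles and bands form an orientable surface of Euler characteristic $-3$. It has three boundary components: one along the bottom sides, one along the top sides, and one that runs between the two kinds of bands. Capping them with disks gives a torus. Every curve is homotopic to the first or the second of these components, so it is contractible. This proves~(ii).

\subsection{Contractible pseudocircles: the upper bound}

We use two known results.

\begin{theorem}[Juvan, Malni\v c and Mohar~\cite{JMM96}; see also Przytycki~\cite{Pr15}]\label{thm:arcs}
On $M_g$ with one puncture, consider simple arcs with both ends at the puncture. If they are pairwise non-homotopic and any two can be drawn with at most $t$ crossings, then their number is bounded in terms of $g$ and $t$.
\end{theorem}

\begin{theorem}[Keszegh and P\'alv\"olgyi~\cite{KP20}]\label{thm:aligned}
Consider finitely many topological disks in the plane, any two of whose boundaries are disjoint or cross twice, and a finite set $S$ of points off the boundaries. Join two points of $S$ if some disk contains them and no other point of $S$. This graph has a crossing-free drawing on $S$ in which every edge lies inside every disk that contains both of its endpoints.
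\end{theorem}

\begin{lemma}\label{lem:winding}
Let $D_1,\dots,D_N$ be disks in an open annulus, any two of whose boundaries are equal, are disjoint or cross twice. Let $\gamma$ be a closed curve made of $N$ consecutive paths, the $t$th of which lies in the interior of $D_t$. Then $\gamma$ winds around the annulus at most $(N-1)/2$ times.
\end{lemma}

\begin{proof}
Regard the annulus as a subset of the plane, and use induction on $N$. For $N\le2$ the union of the disks is simply connected, and the winding number is zero. Let $N\ge3$, and let $x_t$ be the common endpoint of paths $t$ and $t+1$, with indices modulo $N$. We may assume that these points are distinct and lie on no boundary.

Suppose that $x_t\in D_u$ for some $u\notin\{t,t+1\}$. Join $x_t$ to the $u$th path inside $D_u$. This splits $\gamma$ into two closed curves, one following $D_{t+1},\dots,D_u$ and the other $D_u,\dots,D_t$. They use $N_1,N_2<N$ disks, where $N_1+N_2=N+1$. By induction, $\gamma$ winds at most $(N_1-1)/2+(N_2-1)/2=(N-1)/2$ times.

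Otherwise each $D_t$ contains only $x_{t-1}$ and $x_t$. By Theorem~\ref{thm:aligned} we can redraw the paths inside their disks so that $\gamma$ becomes a simple closed curve. This does not change its homotopy class, so $\gamma$ winds at most once.
\end{proof}

Let $\F$ be a simple family of $n\ge3$ contractible pairwise crossing pseudocircles on $M_g$. The universal cover of $M_g$ is a plane; let $\Gamma$ be its group of deck transformations. Each curve of $\F$ bounds a disk, so its lifts are Jordan curves bounding pairwise disjoint disks. Jordan curves in the plane cross an even number of times. Hence each lift of $a\in\F$ meets exactly one lift of $b\in\F$.

Fix $c\in\F$ and a lift $\tilde c$. For $a\in\F$ let $\tilde a$ be the lift that meets $\tilde c$. Define the \emph{color} $h(a,b)\in\Gamma$ of an ordered pair by the condition that $\tilde a$ meets $h(a,b)\tilde b$.

\begin{prop}\label{prop:colors}
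The number $k$ of colors is bounded in terms of $g$.
\end{prop}

\begin{proof}
Choose a base point $o\in c$ on no other curve, and identify $\Gamma$ with $\pi_1(M_g,o)$ using its lift on $\tilde c$. Then $h(a,b)$ is represented by a loop that follows an arc of each of $c,a,b,c$ in turn. This is a walk of bounded length in the graph $a\cup b\cup c$, which has bounded size. Fix a spanning tree of this graph, rooted at $o$. The walk is a product of a bounded number of fundamental loops and their inverses.

Each fundamental loop traverses every edge at most twice, and can be perturbed to a simple loop at $o$. Two such loops, even for different pairs $(a,b)$, follow the union of at most five pseudocircles, which is again a graph of bounded size. So they can be drawn with a bounded number of crossings. By Theorem~\ref{thm:arcs}, with the puncture at $o$, the fundamental loops represent a bounded number of elements of $\Gamma$. The same then holds for the products.
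\end{proof}

Let $\A$ and $\B$ be two disjoint copies of $\F$.

\begin{prop}\label{prop:orders}
For any two distinct colors $i,j$ there is a linear order $<_{ij}$ on $\A\cup\B$ such that, for $a\in\A$ and $b\in\B$, we have $a<_{ij}b$ if $h(a,b)=i$, and $b<_{ij}a$ if $h(a,b)=j$.
\end{prop}

\begin{proof}
If not, the required relations contain a directed cycle $a_1,b_1,\dots,a_N,b_N$, with $h(a_t,b_t)=i$ and $h(a_{t+1},b_t)=j$ for all $t$ modulo $N$. Put $\tau=ij^{-1}$. Any two consecutive curves in the list
\[
\tilde a_1,\quad i\tilde b_1,\quad \tau\tilde a_2,\quad \tau i\tilde b_2,\quad\dots,\quad \tau^{N-1}i\tilde b_N,\quad \tau^N\tilde a_1
\]
cross or coincide, so their disks overlap. Since $M_g$ is orientable and $\tau\ne1$, the quotient of the plane by $\langle\tau\rangle$ is an open annulus. The disks project injectively to it, and their images satisfy the hypothesis of Lemma~\ref{lem:winding}. They carry a closed curve made of $2N$ paths that winds $N$ times around the annulus. This contradicts the lemma.
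\end{proof}

By Proposition~\ref{prop:orders}, a pair $(a,b)$ has color $i$ if and only if $a<_{ij}b$ for all $k-1$ colors $j\ne i$. By the standard range tree argument, a set of pairs defined in this way by $d$ linear orders can be partitioned into products $\A_\ell\times\B_\ell$ with
\[
\sum_\ell(|\A_\ell|+|\B_\ell|)=O(n\log^dn).
\]
Indeed, split $\A\cup\B$ at the median of the last order. For the pairs with $a$ in the first half and $b$ in the second, only $d-1$ orders matter, and we use induction on $d$. The pairs within each half are treated recursively, to depth $O(\log n)$.

Consider one such product, of color $i$. Every curve $\tilde a$ with $a\in\A_\ell$ meets every curve $i\tilde b$ with $b\in\B_\ell$, and these two planar families have no excess. A digon formed by $(a,b)\in\A_\ell\times\B_\ell$ lifts to a digon formed by $\tilde a$ and $i\tilde b$. Shrink these digons to touching points. Divide the touching pairs into four one-sided sets, according to whether each of the two curves is touched from the inside or from the outside. By Theorem~\ref{thm:bipartite}, or trivially if $|\B_\ell|=1$, there are at most $8(|\A_\ell|+|\B_\ell|)$ such digons.

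Summing over all products and all colors gives $O(n\log^{k-1}n)$ digons. This proves~(iii) and completes the proof of Theorem~\ref{thm:surfaces}. \qed

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:main} gives the minimum, but does not describe the families that attain it. By the count in Section~\ref{sec:main}, such a family has exactly $2n-2+\exc(\F)$ touching pairs. Our examples all have excess zero.

\begin{problem}
Is there a simple pairwise intersecting family of $n$ Jordan curves with $(n-1)(n-2)$ intersection points in which some two curves cross more than twice?
\end{problem}

The construction for Theorem~\ref{thm:surfaces}(i) shows that on the torus, $n$ pairwise intersecting curves that cross evenly can have only $n^2-\Omega(n^{4/3})$ intersection points. So Theorem~\ref{thm:main} depends on planarity already in its second-order term. Theorem~\ref{thm:surfaces} rules out a linear answer to the question of~\cite{ADKPR}, but it does not settle that question completely. We have no matching upper bound in~(i), and a gap remains between~(ii) and~(iii).

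\begin{problem}
Fix $g\ge1$. Do $n$ pairwise crossing pseudocircles on $M_g$ always form $O(n^{4/3})$ digons? If they are contractible, do they always form $O(n\alpha(n))$ digons?
\end{problem}

\end{document}
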